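# GOE statistics and Gaussian eigenvectors for random graphs of bounded average degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove bulk universality for Erdős–Rényi and Chung–Lu graphs whose average degree stays fixed as $N\to\infty$. At typical energies in the absolutely continuous spectrum of the limiting tree, the eigenvalues converge to the $\mathrm{Sine}_1$ process, and individual eigenvectors are delocalized and conditionally Gaussian. For $G(N,d/N)$ with $d$ a large constant, this covers $[-(2-\varepsilon)\sqrt d,(2-\varepsilon)\sqrt d]$. The result also applies to power-law degrees with any exponent $\beta>3$.

## 1. Introduction

Let $d_1,\dots,d_N>0$ be deterministic weights. Assume that their empirical law converges, together with its second moment, to the law of a variable $\mathsf d>0$ with $\mathbb E\mathsf d^2<\infty$. The Chung–Lu graph $\mathcal G$ joins each pair $x\ne y$ independently with probability $\min(q_{xy},1)$, where $q_{xy}=d_xd_y/\sum_v d_v$. Constant weights give $G(N,d/N)$. Let $A$ be the adjacency matrix, neither centered nor rescaled, with eigenvalues $\lambda_\alpha$ and a real orthonormal eigenbasis $u_\alpha$.

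### Previous results

Mirlin and Fyodorov [MF] predicted GOE statistics in the delocalized phase of sparse random matrices with fixed connectivity. For graphs with independent edges, the known proofs require diverging degrees.

- Adlam and Che [AC] treated centered or randomly signed Chung–Lu matrices with average degree $N^\kappa$.
- For Erdős–Rényi graphs, bulk universality was proved for $d\gg N^{2/3}$ in [EKYY] and for $d\ge N^\kappa$ in [HLY]. The best result is $d\ge(\log N)^{2+\kappa}$, by Henheik and Knowles [HK]. Delocalization is known for $d\gg\sqrt{\log N}$ [ADK].
- For large fixed $d$, Arras and Bordenave [AB] proved that the limiting Poisson tree has absolutely continuous spectrum.

For random *regular* graphs of fixed degree, He, Huang and Wang [HHW] recently proved bulk universality. They use the local Kesten–McKay law and the Gaussian wave theorem of Backhausz and Szegedy [BS], which has been extended to trees of finite cone type [CT]. Neither input applies here. Our limiting tree is random, its degrees are unbounded, and its density of states has a dense set of atoms.

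### Results

Let $\mathsf d^*$ be the size-biased version of $\mathsf d$. A *branch* is a Galton–Watson tree with offspring law $\mathrm{Poi}(\mathsf d^*)$. The local limit $(T,o)$ of $\mathcal G$ is a root joined to $\mathrm{Poi}(\mathsf d)$ independent branches. Let $\Gamma(z)$ be the resolvent of $T$, and put
$$\rho(E)=\frac1\pi\,\mathbb E\operatorname{Im}\Gamma_{oo}(E+i0),\qquad \Sigma=\{E:\rho(E)>0\}.$$
Thus $\Sigma$ is the essential support of the absolutely continuous spectrum of $T$. Let $\Theta$ be the $\mathrm{Sine}_1$ process of intensity $1/\pi$, the bulk limit of the GOE.

**Theorem 1.** Let $S\subset\Sigma$ be a bounded Borel set.

(a) For every bounded, vaguely continuous function $F$ of a point configuration,
$$\int_S\Big|\,\mathbb E F\Big(\sum_\alpha\delta_{\pi\rho(E)N(\lambda_\alpha-E)}\Big)-\mathbb EF(\Theta)\Big|\,dE\longrightarrow0 .$$

(b) Fix $k$, and let $u_1,\dots,u_k$ belong to the $k$ eigenvalues nearest to $E$. Let $\Lambda_E$ be the law of
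$$\Big(\frac{\operatorname{Im}\Gamma_{oo}(E+i0)}{\pi\rho(E)}\Big)^{1/2}(\gamma_1,\dots,\gamma_k),$$
where the $\gamma_j$ are independent standard Gaussians, independent of $T$. Then, with $\mathcal W_2$ the Wasserstein distance,
$$\int_S\mathbb E\,\mathcal W_2\Big(\frac1N\sum_x\delta_{\sqrt N(u_1(x),\dots,u_k(x))},\ \Lambda_E\Big)dE\longrightarrow0 .$$

By (b), no set of $o(N)$ vertices carries a positive fraction of the mass of such an eigenvector. Theorem 1 does not assume that the degrees are large. When they are large, $\Sigma$ contains the bulk considered in [AC].

**Theorem 2.** Let $\mathsf d=dV$, where $V\ge c_0>0$, $\mathbb EV=1$ and $\mathbb EV^2<\infty$. Let $u(z)\in\mathbb C^+$ solve $u=-\mathbb E[V/(z+Vu)]$. Let $I$ be a compact interval such that $\operatorname{Im}u$ is bounded away from zero on $I+i(0,1]$. Then for $d\ge d_0(V,I)$, almost every point of $\sqrt d\,I$ lies in $\Sigma$.

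**Corollary 3.** Conclusions (a) and (b) hold in the following cases.

1. The graph is $G(N,d/N)$ with fixed $d\ge d_0(\varepsilon)$, and $S=[-(2-\varepsilon)\sqrt d,(2-\varepsilon)\sqrt d]$.
2. The variable $V$ has a Pareto density proportional to $v^{-\beta}$ with $\beta>3$, $d\ge d_0(\beta,R)$ is fixed, and $S=[-R\sqrt d,R\sqrt d]$.

Exceptional energies cannot be avoided. Let $\mathcal A$ be the countable dense set of eigenvalues of finite trees. Each $E\in\mathcal A$ is, with high probability, an eigenvalue of $A$ with multiplicity of order $N$. We prove convergence in measure in $E$, with no rate. We do not determine $\Sigma$ for small $d$.

### Outline and credit

The cavity equation at a real energy has only one non-real solution (Section 3). This gives a local law at scale $K/N$, for large constant $K$, without any quantitative stability estimate (Section 4). Conservation of spectral mass then gives delocalization (Section 5). An entropy inequality forces eigenvectors to be Gaussian (Section 6). Attaching one leaf yields an exact rotation symmetry of the microscopic resolvent, and this symmetry implies the loop equations (Section 7).

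Hyperbolic geometry for tree recursions comes from [FHS], and stationary limits of Nevanlinna functions from [AW]. Comparing star and edge entropies along a heat flow is the idea of [BS]. We implement it with the colored matchings of [BC] and non-backtracking amplitudes as in [AS]. Loop equations are derived from a symmetry of a Gaussian-marked limit in [HHW], where the symmetry comes from switchings. The bootstrap in Section 8 is in the spirit of [DS].

## 2. Preliminaries

**The model.** Since $\max d_x=o(\sqrt N)$, we have $\sum q_{xy}^3\to0$. Replacing the edge probabilities by $q_{xy}/(1+q_{xy})$ therefore changes the law by $o(1)$ in total variation [J]. We make this replacement, so that
$$\mathbb P(\mathcal G)\propto\prod_{xy\in\mathcal G}q_{xy}.\tag{2.1}$$
Given its degrees, $\mathcal G$ is now uniform. It is also the Poisson multigraph, with $\mathrm{Poi}(q_{xy})$ edges and $\mathrm{Poi}(q_{xx}/2)$ loops, conditioned to be simple. That event has probability bounded below. Given its degrees, the multigraph is a uniform matching of half-edges. We put $p_x=d_x/\sum_vd_v$, so $\sum p_x^2\le C/N$.

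We use the following known results.

**(F1) Local convergence** [H, AL, BLS]. The graph, marked by its weights, converges locally in probability. The limit is $T$ from a uniform vertex, and a branch from a vertex with law $p$. The tree $T$ is unimodular, so almost sure properties of the root hold at all vertices. Under the edge-rooted measure $\mathbb E\sum_{v\sim o}$, it consists of two independent branches joined by an edge. These trees are essentially self-adjoint, so spectral measures converge along with the graphs.

**(F2) Weak $L^1$ bound** [G]. If $F$ is the Stieltjes transform of a probability measure and $F^*(E)=\sup_{\eta>0}|F(E+i\eta)|$, then $|\{F^*>t\}|\le C/t$. Hence $\int_S(F^*)^{1/2}\le C_S$ for bounded $S$.

**(F3) I-MMSE formula** [GSV]. If $\varphi$ is a square-integrable vector and $Z$ is an independent standard Gaussian vector, then
$$I(\varphi;\sqrt s\varphi+Z)=\frac12\int_0^s\mathbb E\big\|\varphi-\mathbb E[\varphi\mid\sqrt t\varphi+Z]\big\|^2dt .$$

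**(F4) Bourgade–Huang** [BH, Theorem 1.5, with $\beta=1$]. Let $s$ be a random Nevanlinna function whose representing measure is a point configuration $X$, extended by $s(\bar w)=\overline{s(w)}$. Suppose that $s$ has all moments and that, for all $n\ge1$ and $w_1,\dots,w_n\notin\mathbb R$,
$$\mathbb E\Big[(1+s^2+s')(w_1)\prod_{j\ge2}s(w_j)+2\sum_{j\ge2}\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{l\ne1,j}s(w_l)\Big]=0.\tag{2.2}$$
Then $X$ has the law of $\Theta$.

**Tree resolvents.** For a directed edge $e=(u\to v)$, let $\bar e$ be its reverse. Let $T_e$ be the component of $u$ in $T-uv$, and let $g_e$ be its resolvent entry at $u$. Write $e\to v$ if $e$ ends at $v$, and $f\prec e$ if $f\to u$ and $f\neq\bar e$. Schur's formula gives
$$g_e=\frac{-1}{z+\sum_{f\prec e}g_f},\quad\Gamma_{vv}=\frac{-1}{z+\sum_{e\to v}g_e},\quad\Gamma_{uv}=-g_e\Gamma_{vv},\quad\Gamma_{uu}=g_e+g_e^2\Gamma_{vv}.\tag{2.3}$$

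We remove from $\Sigma$ a null set containing $\mathcal A$; note that $0\in\mathcal A$. We may then assume that for $E\in\Sigma$ all these quantities almost surely have finite nonzero boundary values, and that $\rho(E)<\infty$.

At such an energy, $y_e=\operatorname{Im}g_e$ satisfies $y_e=|g_e|^2\sum_{f\prec e}y_f$. So for a branch, $\mathbb P(y=0)$ is a fixed point, different from $1$, of the offspring generating function. It therefore equals the extinction probability. Finite branches have $y=0$, so
$$y_e>0\iff T_e\text{ is infinite}.\tag{2.4}$$

An edge is in the *core* if $T_e$ and $T_{\bar e}$ are both infinite. For a function $\varphi$ on $T$ and a core edge $e=(u\to v)$, define the amplitude
$$a_e(\varphi)=\frac{\varphi(u)+g_e\varphi(v)}{\sqrt{y_e}} .$$
Put $a_e=0$ off the core.

Let $\mathbb P_\infty$ be the law of a branch conditioned to be infinite. Call a vertex *infinite* if its subtree is infinite. Under $\mathbb P_\infty$ the root has $J\ge1$ infinite children. Their subtrees are independent with law $\mathbb P_\infty$, and $\mathbb P_\infty(J\ge2)>0$.

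## 3. Two properties of the tree

For a law $\nu$ on $\mathbb C^+\cup\mathbb R$, let $\mathcal T_z\nu$ be the law, on the Riemann sphere, of $-1/(z+\sum_{i\le n}g_i)$. Here $n\sim\mathrm{Poi}(\mathsf d^*)$, and the $g_i$ are independent with law $\nu$. Let $\nu_E$ be the law of $g(E+i0)$ for a branch.

**Lemma 4.** Let $E\in\Sigma$. If $\mathcal T_E\nu=\nu$ and $\nu(\mathbb C^+)>0$, then $\nu=\nu_E$.

*Proof.* By Kolmogorov extension, attach to a branch values $g_v$ that obey the recursion, with the values in generation $n$ independent of law $\nu$ given the first $n$ generations. Let $g'_v$ be the true boundary values. The subtrees of the children, marked by $(g,g')$, are independent copies of the whole. On finite subtrees, $g=g'\in\mathbb R$. On infinite ones both values are non-real, by the argument for (2.4).

For $g,g'\in\mathbb C^+$ put
$$c(g,g')=\frac{|g-\overline{g'}|}{2\sqrt{\operatorname{Im}g\operatorname{Im}g'}}\ge1 .$$
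This quantity is invariant under Möbius automorphisms of $\mathbb C^+$. With $\theta_i=\operatorname{Im}g_i/\sum_j\operatorname{Im}g_j$, and $\theta_i'$ defined likewise,
$$c\Big(\sum g_i,\sum g_i'\Big)\le\sum_i\sqrt{\theta_i\theta_i'}\;c(g_i,g_i'),\qquad\sum_i\sqrt{\theta_i\theta_i'}\le1.\tag{3.1}$$
Write $c_v=c(g_v,g'_v)$. Let $c^*\in[1,\infty]$ be the essential supremum of $c_o$ under $\mathbb P_\infty$. We claim that $\mathbb P_\infty(c_o=c^*)>0$. Suppose instead that $c_o<c^*$ almost surely.

From an infinite vertex, descend to the first vertex with at least two infinite children, and call those children its *successors*. Let $v$ be a successor of $o$, and $u$ a successor of $v$. Then
$$g_o=\Phi_1(k_1+g_v),\qquad g_v=\Phi_2(k_2+g_u),$$
and the same holds for $g'$ with $k_1',k_2'$ in place of $k_1,k_2$. Here $k_i,k_i'\in\mathbb C^+$ are sums over the other infinite siblings, and the $\Phi_i$ are automorphisms of $\mathbb C^+$. All these data are determined outside the marked subtree of $u$.

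The value $\Phi_2(\infty)$ is zero or a resolvent entry of a finite tree, so it is finite because $E\notin\mathcal A$. Thus $\Phi_2$ maps $k_2+\mathbb C^+$ and $k_2'+\mathbb C^+$ to bounded discs. So $|g_v|,|g'_v|\le b_u$ for a finite $b_u$ determined by the outside data. Consequently
$$c_o\le C_u:=\sup\{c(k_1+x,k_1'+x'):x,x'\in\mathbb C^+,\ |x|,|x'|\le b_u,\ c(x,x')\le c^*\}.$$

We have $C_u<c^*$. If $c^*=\infty$, this follows by compactness. If $c^*<\infty$, it follows from (3.1), since $c(k_1,k_1')<c^*$ and the weight of this term is bounded below.

If $c_o>t$, then (3.1) gives a second successor $u$ with $c_u>t$, and necessarily $C_u>t$. By the branching property,
$$\mathbb P_\infty(c_o>t)\le\mathbb P_\infty(c_o>t)\ \mathbb E_\infty\sum_u\mathbf 1\{C_u>t\}.$$
The number of second successors has finite mean, so the last factor tends to $0$ as $t\uparrow c^*$. Hence $\mathbb P_\infty(c_o>t)=0$ for some $t<c^*$. This contradiction proves the claim.

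In particular $c^*<\infty$. The event $c_o=c^*$ forces $c_i=c^*$ for every infinite child. Its probability $q>0$ thus satisfies $q\le\mathbb E_\infty q^J$, which gives $q=1$.

Both inequalities in (3.1) are therefore equalities. So infinite siblings have the same ratio $\operatorname{Im}g/\operatorname{Im}g'$ and the same argument of $g-\overline{g'}$. Siblings are independent, so both quantities are deterministic. The identities
$$\operatorname{Im}g_o=|g_o|^2\sum\operatorname{Im}g_i,\qquad g_o-\overline{g_o'}=g_o\overline{g_o'}\sum(g_i-\overline{g_i'})$$
now give $|g_o|=|g_o'|$ and $g_o\overline{g_o'}>0$. Hence $g_o=g_o'$. ∎

Let $\mu_v$ be the spectral measure of $T$ at $v$.

**Lemma 5.** There is a deterministic null set $\mathcal N$ such that $\mathbb E\mu_o(B)=\int_B\rho$ for all Borel sets $B\subset\Sigma\setminus\mathcal N$.

*Proof. Step 1: a small moment.* Let $\kappa(g)=(1+|g|^2)/\operatorname{Im}g$. Then $\kappa(-1/g)=\kappa(g)$, and $\kappa(g+k)\le\kappa(g)(1+|k|)^2$ when $\operatorname{Im}k\ge0$.

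Take $z=E+i\eta$ with $\eta\in(0,1]$. For each infinite child $j$ of the root of a branch,
$$\kappa(g)\le\kappa(g_j)L_j,\qquad L_j=\Big(1+|z|+\sum_{i\ne j}|g_i|\Big)^2 .$$
For almost every $E\in\Sigma$, (F2) bounds $\mathbb E_\infty\max_jL_j^{1/4}$ uniformly in $\eta$. By (2.4) there is $t$ such that the event $\mathcal E=\{J\ge2,\ \kappa(g_2)\le t\}$ has probability bounded below, uniformly in $\eta$. Use $j=2$ on $\mathcal E$ and $j=1$ off it. By independence, for $a\le1/4$,
$$\mathbb E_\infty\kappa^a\le\mathbb E_\infty\kappa^a\cdot\mathbb E_\infty[L_1^a;\mathcal E^c]+Ct^a .$$
The left side is finite for each $\eta>0$. By Hölder's inequality, $\sup_\eta\mathbb E_\infty[L_1^a;\mathcal E^c]<1$ for small $a=a(E)>0$. Hence $\sup_\eta\mathbb E_\infty\kappa^a<\infty$.

*Step 2: vertices with many infinite branches.* Let $J_v$ count the infinite branches at $v\in T$. On $\{J_o\ge k\}$ we have $|\Gamma_{oo}|\le\prod_{i\le k}\kappa(g_i)^{1/k}$, with independent factors. So the sets
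$$\Sigma_k=\Big\{E\in\Sigma:\ \sup_{0<\eta\le1}\mathbb E\big[|\Gamma_{oo}(E+i\eta)|^2;J_o\ge k\big]<\infty\Big\}$$
cover almost all of $\Sigma$.

By uniform integrability, the absolutely continuous part of $\mathbb E[\mu_o;J_o\ge k]$ agrees on $\Sigma_k$ with $\mathbb E[\mu_o^{\rm ac};J_o\ge k]$. Therefore the restriction of $\mathbb E[\mu_o^{\rm sing};J_o\ge k]$ to $\Sigma_k$ is carried by a null set. Let $\mathcal N$ contain these null sets, the set $\Sigma\setminus\bigcup_k\Sigma_k$, and a null set carrying the singular part of the mean spectral measure of a branch.

Almost surely, $\mu_v^{\rm sing}(\Sigma_k\setminus\mathcal N)=0$ whenever $J_v\ge k$. An infinite $T$ almost surely has such vertices for every $k$.

*Step 3: propagation.* It suffices to prove the following almost sure statement: if $B\subset\mathcal N^c$ is Lebesgue null and $\mu_v(B)=0$, then $\mu_u(B)=0$ for all $u\sim v$. Indeed, every $\mu_v$ is then absolutely continuous on $\Sigma\setminus\mathcal N$.

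Let $u_1,u_2,\dots$ be the neighbors of $v$, and let $\mu^i$ be the spectral measures of their branches. Let $Z$ be a null set carrying the singular part of $\mu^1$ and determined by the first branch. By independence, $\mu^i(Z\setminus\mathcal N)=0$ for $i\ne1$.

Write the adjacency operator of $T$ as $A_T=A'+\delta_v\chi^*+\chi\delta_v^*$, with $\chi=\sum_i\delta_{u_i}$. The projection $\Pi=\mathbf 1_B(A_T)$ annihilates $\delta_v$, and hence also $\chi=A_T\delta_v$. So $\Pi$ commutes with $A'$, and $\Pi\mathbf 1_B(A')=\Pi$. Therefore
$$\Pi\delta_{u_1}=\Pi\mathbf 1_B(A')\delta_{u_1}=\Pi\mathbf 1_{B\cap Z}(A')\chi=\mathbf 1_{B\cap Z}(A')\Pi\chi=0.\qquad∎$$

## 4. A local law at the microscopic scale

Let $G(z)=(A-z)^{-1}$, and let $o$ be a uniform vertex. Let $\mathcal G_n$ and $T_n$ be the balls of radius $n$ around the roots.

**Proposition 6.** For bounded $S\subset\Sigma$, every $n$, and every bounded continuous $F$,
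$$\lim_{K\to\infty}\limsup_{N\to\infty}\int_S\big|\mathbb EF(\mathcal G_n,G_{oo}(E+iK/N))-\mathbb EF(T_n,\Gamma_{oo}(E+i0))\big|\,dE=0 .$$

*Proof.* Throughout, $z=E+i\eta$ with $K/N\le\eta\le1$, and $o(1)$ refers to $N\to\infty$ followed by $K\to\infty$. Put $\hat\nu_z=\sum_xp_x\delta_{G_{xx}(z)}$.

Metrize weak convergence on the sphere by $\operatorname{dist}(\nu,\nu')=\sum_{j\ge1}2^{-j}|\nu(f_j)-\nu'(f_j)|$. Here the $f_j$ are real, bounded by $1$, and $1$-Lipschitz for the chordal metric. The set $\mathcal K_b$ of laws on $\mathbb C^+\cup\mathbb R$ with $\int|g|^{1/2}d\nu\le b$ is compact, and $\mathcal T_z\nu$ is jointly continuous in $z$ and $\nu\in\mathcal K_b$.

Let $\Omega_b(E)$ be the event that $\hat\nu_{E+i\eta}\in\mathcal K_b$ for all $\eta$. By (F2), $\int_S\mathbb P(\Omega_b(E)^c)\,dE\le C/b$.

*Step 1: deleting and sampling vertices.* Let $G^{(x)}$ be the resolvent with $x$ deleted. We have $G_{yy}-G^{(x)}_{yy}=G_{xy}^2/G_{xx}$, and Ward's identity gives $\sum_y|G_{xy}|^2\le|G_{xx}|/\eta$. By Cauchy–Schwarz,
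$$\sum_{y\neq x}p_y\big(1\wedge|G_{yy}-G_{yy}^{(x)}|\big)\le\frac C{\sqrt{N\eta}},\qquad\sum_yp_y|G_{xy}|\le C\sqrt{\frac{|G_{xx}|}{N\eta}}.\tag{4.1}$$
These bounds are deterministic and hold in every subgraph.

They have the following consequence. Suppose $\hat\nu_z\in\mathcal K_b$. Let $G'$ be the resolvent after deleting boundedly many vertices, and let $v_1,\dots,v_m$ be independent samples from $p$. Then the law of the matrix $(G'_{v_iv_j})$ is within $o(1)$, in Prokhorov distance, of the law of a diagonal matrix with independent entries of law $\hat\nu_z$. The error is uniform in $z$ and in the graph.

*Step 2: the cavity equation.* Let $\mathbb E_x$ average over the edges at $x$. For bounded $d_x$, the neighbors of $x$ are, up to $o(1)$ in total variation, $\mathrm{Poi}(d_x)$ independent samples from $p$. They are independent of $G^{(x)}$, and
$$G_{xx}=-\Big(z+\sum_{v,v'\sim x}G^{(x)}_{vv'}\Big)^{-1}.$$
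Also $\sum_xp_x\delta_{d_x}$ converges to the law of $\mathsf d^*$. So on $\Omega_b(E)$, uniformly in $\eta$,
$$\sum_xp_x\mathbb E_xf_j(G_{xx})=(\mathcal T_z\hat\nu_z)(f_j)+o(1).$$

Put $Z_j=\sum_xp_x(1-\mathbb E_x)f_j(G_{xx})$. For $x\ne y$, the variable $(1-\mathbb E_y)f_j(G^{(x)}_{yy})$ does not depend on the edges at $x$. It is therefore orthogonal to $(1-\mathbb E_x)f_j(G_{xx})$. By (4.1),
$$\mathbb EZ_j^2\le C(N\eta)^{-1/2}.$$
Over a geometric grid of values $\eta\ge K/N$, these bounds sum to $O(K^{-1/2})$. Fix such a grid ratio and $\varepsilon_0>0$. Then on $\Omega_b(E)$, outside an event of probability $o(1)$,
$$\operatorname{dist}(\hat\nu_z,\mathcal T_z\hat\nu_z)<\varepsilon_0\quad\text{at every grid point}.\tag{4.2}$$

*Step 3: continuity.* Fix $E\in\Sigma$. Let $2\delta$ be smaller than the distance from $\nu_E$ to the laws carried by $\mathbb R$. By Lemma 4, the compact set
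$$\{\nu\in\mathcal K_b:\ \delta\le\operatorname{dist}(\nu,\nu_E)\le2\delta\}$$
contains no fixed point of $\mathcal T_E$. So there are $\varepsilon_0,\eta_0>0$ such that $\operatorname{dist}(\nu,\mathcal T_z\nu)\ge\varepsilon_0$ on this set whenever $\eta\le\eta_0$. After decreasing $\eta_0$, (F1) gives $\operatorname{dist}(\hat\nu_{E+i\eta_0},\nu_E)<\delta$ with high probability.

Since $|\partial_\eta G_{xx}|\le|G_{xx}|/\eta$, the measure $\hat\nu_z$ is $1$-Lipschitz in $\log\eta$. Take a grid from $\eta_0$ down to $K/N$ with logarithmic steps between $\delta/4$ and $\delta/2$. By (4.2), $\hat\nu_z$ can neither enter nor jump over the above set. Letting $\delta\to0$ and $b\to\infty$, we find that $\hat\nu_{E+iK/N}\to\nu_E$ in measure for $dE\otimes\mathbb P$.

Finally, reveal $\mathcal G_n$ and delete it. The edges from its boundary to the remaining graph are independent of that graph. Apply Step 1 to their endpoints and use Schur's formula. Asymptotically, $G_{oo}$ is the output of (2.3) on $T_{n+1}$, with independent inputs of law $\nu_E$ in generation $n+1$. Jointly with $T_n$, this output has the law of $\Gamma_{oo}(E+i0)$. ∎

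## 5. Microscopic limits

Fix a compact set $S\subset\Sigma\setminus\mathcal N$ of positive measure. Let the energy $E$ be random and independent of the graph. Its density may depend on $N$, but is supported in $S$ and bounded by a constant $C_0$. Order the eigenvalues by distance from $E$, and put
$$x_\alpha=N(\lambda_\alpha-E),\qquad\psi_\alpha=\sqrt Nu_\alpha,\qquad M_N(w)=G_{oo}(E+w/N)=\sum_\alpha\frac{\psi_\alpha(o)^2}{x_\alpha-w}.$$
Integrating over $E$ first gives
$$\mathbb E\#\{\alpha:|x_\alpha|\le L\}\le2C_0L.\tag{5.1}$$

Let $Q_N$ be the empirical law, over $o$, of the marked rooted graph $(\mathcal G,o,(\psi_\alpha)_\alpha)$. We regard the $x_\alpha$ as points of $[-\infty,\infty]$. The marks are tight because $\mathbb E\psi_\alpha(o)^2=1$. The functions $M_N$ are tight for locally uniform convergence, by (F2) and Montel's theorem.

Pass to a subsequence along which everything converges jointly in law, to $(E,x,Q,(T,o,\psi),M)$. Given $(E,x,Q)$, the marked tree has law $Q$. This law is unimodular, and its unmarked marginal is the law of $T$. Hence $T$ is independent of $(E,x,Q)$. By Lusin's theorem, any fixed Borel function of $E$ can be included in the convergence.

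From now on we discard the indices with $|x_\alpha|=\infty$. For the others, $A_T\psi_\alpha=E\psi_\alpha$ pointwise. Tree resolvents are evaluated at $E+i0$.

**Proposition 7.** The limit has the following properties.

1. $M(iK)\to\Gamma_{oo}$ in probability as $K\to\infty$. The Nevanlinna function $M$ has representing measure $\sum_\alpha\psi_\alpha(o)^2\delta_{x_\alpha}$ and no linear term.
2. Almost surely, $\mathbb E_Q\psi_\alpha(o)\psi_\beta(o)=\delta_{\alpha\beta}$.
3. Almost surely, $\mathbb E_Q[\psi_\alpha(o)\mid T]=0$.
4. Almost surely, $\mathbb E_Q\sum_{e\to o}|a_e(\psi_\alpha)|^2<\infty$.

*Proof.* (1) By Proposition 6, $(E,T,M(iK))$ converges in law to $(E,T,\Gamma_{oo})$. Since $\Gamma_{oo}$ is a function of $(E,T)$, the convergence holds in probability. This excludes a linear term. Representing measures converge vaguely, and (5.1) identifies the limit.

(2) We have $\psi_\alpha(o)^2\le(1+x_\alpha^2)\operatorname{Im}M_N(i)$. So orthonormality passes to the limit if $\operatorname{Im}M_N(i)$ is uniformly integrable. It suffices to prove this when $E$ is uniform on $S$, along any subsequence as above.

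The mean eigenvalue distribution, convolved with a Cauchy kernel of vanishing width, converges weakly to $\mathbb E\mu_o$. Since $S$ is closed, Lemma 5 gives
$$\limsup_N\mathbb E\operatorname{Im}M_N(w)\le\frac\pi{|S|}\int_S\rho=\mathbb E\operatorname{Im}\Gamma_{oo}.$$
By Fatou's lemma, $h(w)=\mathbb E\operatorname{Im}M(w)$ is a harmonic function bounded by $\mathbb E\operatorname{Im}\Gamma_{oo}$.

Shifting $E$ by $t/N$ changes its law by $o(1)$ in total variation. So $h$ depends only on $\operatorname{Im}w$, and is therefore constant. By (1) and Fatou's lemma, this constant is at least $\mathbb E\operatorname{Im}\Gamma_{oo}$. Thus $\mathbb E\operatorname{Im}M_N(i)\to\mathbb E\operatorname{Im}M(i)$. For nonnegative variables converging in law, this implies uniform integrability.

(3) Let $f$ be a local function of the rooted graph with $|f|\le1$. By Parseval's identity, $\sum_\alpha(\mathbb E_{Q_N}[\psi_\alpha(o)f])^2\le1$. Given the graph, each eigenvalue lies within $L/N$ of $E$ with probability at most $2C_0L/N$. So the part of the sum with $|x_\alpha|\le L$ tends to zero. A countable family of functions $f$ gives (3).

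(4) Take nonnegative $\chi,h\in C_c(\mathbb R)$, a bounded nonnegative local function $f$ of an edge-rooted graph, and $c\in\mathbb R^2$. At finite $N$, integration over $E$ gives
$$\mathbb E\,h(E)\sum_{v\sim o}f\sum_\alpha\chi(x_\alpha)\big(c_1\psi_\alpha(o)+c_2\psi_\alpha(v)\big)^2\le C_0\|\chi\|_1\,\mathbb E\sum_{v\sim o}f\int h\,d\mu_c+o(1),$$
where $\mu_c$ is the spectral measure of $c_1\delta_o+c_2\delta_v$. By Fatou's lemma and (F1), this inequality persists in the limit.

It compares two measures on pairs (energy, edge-rooted tree). The left one is absolutely continuous with respect to the product of $dE$ and the tree measure. It is therefore dominated by the absolutely continuous part of the right one. In terms of densities, the matrix $\sum_\alpha\chi(x_\alpha)\psi_\alpha\psi_\alpha^{\mathsf T}$ on $\{o,v\}$ is bounded in mean by $C\operatorname{Im}\Gamma$.

Evaluate this matrix inequality on the complex vector $c=(g_e,1)/\sqrt{y_e}$, where $e=(v\to o)$ is a core edge. By (2.3), $c^{\mathsf T}\Gamma=(0,g_e)/\sqrt{y_e}$, and so $c^{\mathsf T}(\operatorname{Im}\Gamma)\bar c=1$. Hence
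$$\mathbb E\sum_\alpha\chi(x_\alpha)\sum_{e\to o}|a_e(\psi_\alpha)|^2\le C\,\mathbb E\mathsf d.\qquad∎$$

## 6. Eigenvectors are Gaussian

Call a law $Q$ of $(T,o,\varphi)$, with real marks, *realizable* if every neighborhood $\mathcal U$ of $Q$ satisfies
$$\limsup_N\mathbb P\big(\text{for some }\varphi\in\mathbb R^N\text{ the empirical law of }(\mathcal G,o,\varphi)\text{ lies in }\mathcal U\big)>0 .$$
Such a law is unimodular. In particular, the conditional law of $\varphi$ given $T$ does not depend on the root.

**Theorem 8.** Fix $E\in\Sigma$. Let $Q$ be realizable, with $A_T\varphi=E\varphi$ and $\mathbb E\sum_{e\to o}|a_e(\varphi)|^2<\infty$. Then there is a constant $\sigma\ge0$ such that, given $T$, the variable $\varphi(o)$ is Gaussian with variance $\sigma^2\operatorname{Im}\Gamma_{oo}$.

### 6.1. Euclidean structure

Since $E\notin\mathcal A$, we have $\varphi=0$ when $T$ is finite. If $T_e$ is finite and $e=(u\to v)$, then $\varphi(u)=-g_e\varphi(v)$ and $\operatorname{Im}\Gamma_{uu}=g_e^2\operatorname{Im}\Gamma_{vv}$. So it suffices to consider core vertices.

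Let $v$ have core neighbors $u_1,\dots,u_k$, where $k\ge2$. Let $\tilde E\in\mathbb R$ be $E$ plus the sum of $g_e$ over the finite branches at $v$. The values of $\varphi$ at $v,u_1,\dots,u_k$ lie in the $k$-dimensional space
$$V_v=\Big\{\sum_i\varphi(u_i)=\tilde E\varphi(v)\Big\}.$$
For a core edge $e$, let $V_e=\mathbb R^2$ be the space of values at its endpoints.

Set $U_{ef}=-g_e\sqrt{y_f/y_e}$ for core edges $f\prec e$, and $U_{ef}=0$ otherwise. The core rows of $U$ have norm $1$. Substitution in (2.3) gives, also for complex solutions $\varphi$,
$$a=Ua,\qquad\varphi(v)=-\Gamma_{vv}\sum_{e\to v}\sqrt{y_e}\,a_e.\tag{6.1}$$

Give $V_v\otimes\mathbb C$ the squared norm $\sum_{e\to v}|a_e|^2$, and give $V_e\otimes\mathbb C$ the squared norm $|a_e|^2+|a_{\bar e}|^2$. For $e=(u\to v)$,
$$|a_e|^2=\frac{|\varphi(u)+(\operatorname{Re}g_e)\varphi(v)|^2}{y_e}+y_e|\varphi(v)|^2+2\operatorname{Im}\big(\varphi(u)\overline{\varphi(v)}\big).$$
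The last terms cancel in both sums. So both norms are complexifications of real Euclidean norms.

By (6.1), $a_e$ and $a_{\bar e}$ are orthonormal functionals on $V_v\otimes\mathbb C$. Hence the restriction $V_v\to V_e$ is an orthogonal projection onto a plane, which we identify with $V_e$. Also by (6.1), the functional $\varphi\mapsto\varphi(v)$ has squared norm $|\Gamma_{vv}|^2\sum_{e\to v}y_e=\operatorname{Im}\Gamma_{vv}$.

Given $T$, let $\mathcal J_v$ and $\mathcal J_e$ be the mutual informations $I(\varphi;\sqrt2\varphi+Z)$ in $V_v$ and in $V_e$. Set them to zero off the core. Equivalently, one observes the amplitudes with independent standard complex Gaussian noise, because the imaginary part of that observation in $V\otimes\mathbb C$ is pure noise.

### 6.2. The entropy inequality

**Lemma 9.** $\ \mathbb E\mathcal J_o\ge\frac12\mathbb E\sum_{e\to o}\mathcal J_e$.

*Proof.* Fix $\varepsilon\in(0,1)$ and put $r=\sqrt{1-\varepsilon}$. Let $\zeta_e,\zeta'_e$ be independent standard complex Gaussians on the directed edges. Define
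$$\xi=\sqrt\varepsilon\sum_{k\ge0}(rU)^k\zeta,\qquad Y=a+\xi,\qquad P_e=(Y_e,(UY)_{\bar e}).$$
Write $\mathrm{KL}(\cdot)$ for relative entropy with respect to the standard complex Gaussian law. We first prove that
$$\mathbb E\,\mathrm{KL}\big((Y_e)_{e\to o}\mid T\big)+\frac12\mathbb E\sum_{e\to o}I(P_e;P_{\bar e}\mid T)\le\mathbb E\sum_{e\to o}\big(|Y_e|^2-1-\log\varepsilon\big).\tag{6.2}$$

*Step 1: local approximation.* Let $\tau_0(e)$ be trivial, and let $\tau_{k+1}(e)$ be the multiset $\{\tau_k(f):f\prec e\}$. For fixed $R$, the *color* of $e$ is $(\tau_R(e),\tau_R(\bar e))$. This definition also makes sense in a multigraph.

For $f\prec e$, let $B_{ef}$ be the conditional expectation of $U_{ef}$ given the list of colors at their common vertex. Set it to zero if that vertex has degree above $R$. The rows of $B$ have norm at most $1$, and $B\to U$ entrywise as $R\to\infty$.

Choose bounded continuous functions $b_e$ of the color of $e$ and of the two values of $\varphi$ on $e$, such that $\mathbb E\sum_{e\to o}|b_e-a_e|^2\to0$. Put
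$$Y^R=b+\sqrt\varepsilon\,\mathsf p(B)\zeta+R^{-1}\zeta',\qquad\mathsf p(\lambda)=\sum_{k<R}(r\lambda)^k,\qquad P^R_e=(Y^R_e,(BY^R)_{\bar e}).$$
Then $Y^R\to Y$ in $L^2$. As $R\to\infty$, the colors at the root generate the tree, and the color of an edge generates the edge-rooted tree. So the corresponding conditional laws converge weakly, in probability. Relative entropy and mutual information are nonnegative and lower semicontinuous. It is therefore enough to prove (6.2) for $Y^R$ and $P^R$, conditioning on these colors instead of $T$. Fix $R$.

*Step 2: a random matching.* By realizability and a diagonal argument, along a subsequence there are events of probability $e^{-o(N)}$ with two properties. On these events the graph has a vector $\varphi$ whose empirical law tends uniformly to $Q$. Also, the number $m$ of directed edges satisfies $m/N\to\mathbb E\mathsf d$. The same events have probability $e^{-o(N)}$ in the Poisson multigraph.

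Identify each directed edge with the half-edge at its endpoint. Condition on the degrees and on the colors of all half-edges, choosing values for which the event still has probability $e^{-o(N)}$. By induction on $k$, any matching that pairs each color with its reverse reproduces all $\tau_k$ with $k\le R$. So the conditional law is uniform on the set $\mathfrak M$ of such matchings.

Let $\mathfrak m$ be uniform on the part of $\mathfrak M$ where the event holds. Then $H(\mathfrak m)=\log|\mathfrak M|-o(N)$. Define $Y^R\in\mathbb C^m$ on this graph by the formula in Step 1.

*Step 3: the determinant.* We have $\|B\|\le R$. Since the graph is locally a tree, for each $k\geq1$,
$$\operatorname{tr}B^k=o(N),\qquad\sum_j|\lambda_j(B)|^{2k}\le\|B^k\|_{\rm HS}^2\le m+o(N).$$
So every limit of the eigenvalue distribution of $B$ lives on the closed unit disc and integrates $\lambda^k$ to zero for $k\ge1$. On that disc $\log\mathsf p$ is holomorphic and vanishes at $0$. Hence $\log|\mathsf p|$ integrates to zero. Weyl's majorization of eigenvalues by singular values now gives
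$$\log\det\big(\varepsilon\,\mathsf p(B)\mathsf p(B)^*+R^{-2}\big)\ge\sum_j\log\big(\varepsilon|\mathsf p(\lambda_j)|^2+R^{-2}\big)\ge m\log\varepsilon-o(N).$$
Given $\mathfrak m$, the vector $Y^R$ is Gaussian with this covariance matrix. So its conditional differential entropy is at least $m\log(\pi e\varepsilon)-o(N)$. Equivalently,
$$\mathrm{KL}(Y^R)+I(Y^R;\mathfrak m)\le\mathbb E\|Y^R\|^2-m-m\log\varepsilon+o(N).\tag{6.3}$$

*Step 4: localization.* Divide (6.3) by $N$. The right side converges to the required expression. By superadditivity, $\mathrm{KL}(Y^R)\ge\sum_v\mathrm{KL}((Y^R_e)_{e\to v})$. Convexity and lower semicontinuity then give the first term of (6.2) as a lower bound.

For the second term, fix a finite set of colors that is closed under reversal. Fix also a finite partition of $\mathbb C^2$ whose boundaries are null for the limiting laws. Label $e$ by the cell containing $P_e^R$. This label depends only on $Y^R$ and on the fixed colors, and not otherwise on $\mathfrak m$.

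For a color $t$ in our set, let $m_t$ be the number of edges of that color. Let $\omega_t$ be the empirical law of the pair of labels of $(e,\bar e)$ over those edges. Given $\mathfrak m$, each label is independent of all but boundedly many others. So $\omega_t$ converges in probability to the corresponding law on the tree.

For fixed labels there are $N^{O(1)}$ possible values of $(\omega_t)$. By Stirling's formula, the number of matchings producing a given value is at most
$$|\mathfrak M|\exp\Big(-\frac12\sum_tm_tI(\omega_t)+O(\log N)\Big),$$
where $I(\omega_t)$ is the mutual information of the two coordinates. Hence
$$I(Y^R;\mathfrak m)=H(\mathfrak m)-H(\mathfrak m\mid Y^R)\ge\frac12\sum_tm_t\,\mathbb EI(\omega_t)-o(N).$$
Let $N\to\infty$, then refine the partition and enlarge the set of colors. This proves (6.2).

*Step 5: evaluation.* Given $T$, the variables $(\xi_e)_{e\to o}$ are independent. They have variance $1$ on the core and $\varepsilon$ off it. Each non-core edge contributes $\varepsilon-1-\log\varepsilon$ both to the first term of (6.2) and to its right side. The core edges contribute $\mathbb E\sum_{e\to o}|a_e|^2-\mathbb E\mathcal J_o$ to the first term.

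For a core edge, the differential entropy of $P_e$ given $T$ is $\mathcal J_e+2\log(\pi e)$. Moreover,
$$Y_e-r(UY)_e=(1-r)a_e+\sqrt\varepsilon\zeta_e,$$
$$(UY)_{\bar e}-rY_{\bar e}=(1-r)a_{\bar e}+\varepsilon(U\xi)_{\bar e}-r\sqrt\varepsilon\zeta_{\bar e}.$$
In both lines the subtracted term on the left is a function of $P_{\bar e}$, and the noise on the right has variance $\varepsilon$. Since $1-r\le\varepsilon$ and Gaussians maximize entropy,
$$I(P_e;P_{\bar e}\mid T)\ge\mathcal J_e-2\log\varepsilon-\varepsilon\,\mathbb E\big[|a_e|^2+|a_{\bar e}|^2\mid T\big].$$
Insert this into (6.2). The logarithms cancel, and letting $\varepsilon\to0$ proves the lemma. ∎

### 6.3. Proof of Theorem 8

Let $O_v=\sqrt t\varphi+Z$ in $V_v$, and let $O_e$ be its projection onto $V_e$. All conditional expectations below are also given $T$. By (F3), mass transport and Pythagoras' theorem,
$$\frac12\mathbb E\sum_{e\to o}\mathcal J_e-\mathbb E\mathcal J_o=\frac12\int_0^2\mathbb E\sum_{e\to o}\big|\mathbb E[a_e\mid O_o]-\mathbb E[a_e\mid O_e]\big|^2dt .$$
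By Lemma 9 the integrand vanishes for some $t>0$, which we fix. The map $a_e:V_e\to\mathbb C$ is injective on real vectors. So the projection of $\mathbb E[\varphi\mid O_v]$ onto $V_e$ equals the posterior mean in $V_e$ given $O_e$.

Let $\Psi_v$ be the logarithm of the density of $O_v$ with respect to the standard Gaussian law, and define $\Psi_e$ likewise. These functions are smooth, and $\nabla\Psi_v(y)=\sqrt t\,\mathbb E[\varphi\mid O_v=y]$. Hence the Hessian $H_v(y)$ of $\Psi_v$ preserves each plane $V_e$, and restricts there to the Hessian $H_e$ of $\Psi_e$.

*Vertices of core degree $k\ge3$.* Let $n_0\in V_v$ represent the functional $\varphi(v)$. Let $n_i$ be the component orthogonal to $n_0$ of the vector representing $\varphi(u_i)$. The edge planes are $\operatorname{span}(n_0,n_i)$. The vectors $n_1,\dots,n_k$ span $n_0^\perp$, and their only linear relation is $\sum_{i\geq 1}n_i=0$.

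Two edge planes meet in $\mathbb Rn_0$. So $n_0$ is an eigenvector of $H_v(y)$, and hence so is each $n_i$. The relation among the $n_i$ forces them to have a common eigenvalue $\beta_v(y)$.

This eigenvalue is constant. Take orthonormal coordinates, with index $0$ along $n_0$. The Hessian is diagonal in these coordinates. For any index $l$ choose $j\notin\{0,l\}$, which is possible since $k\ge3$. Then $\partial_l\beta_v=\partial_j(\partial_l\partial_j\Psi_v)=0$.

*Propagation along the core.* At a vertex of core degree two, $V_v$ coincides with both edge planes. Let $v,v'$ be vertices of core degree at least three, joined by a path whose interior vertices have core degree two. All planes along this path are identified. In this plane, $\{\varphi(v)=0\}$ and $\{\varphi(v')=0\}$ are eigenlines of $H_e$, with constant eigenvalues $\beta_v$ and $\beta_{v'}$.

These lines are distinct. This is clear if $v\sim v'$. Otherwise, a nonzero solution vanishing at $v$ and $v'$ would make $E$ an eigenvalue of the finite tree between them. So every $H_e$ and every $H_v$ is constant in $y$. Moreover, the spectrum of $H_e$ is the same for all core edges of $T$.

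This spectrum is deterministic. Root $T$ at a core edge, and on each side repeatedly follow a uniformly chosen infinite child. This represents $T$ as a bi-infinite path with i.i.d. forests attached. A function of $T$ that does not depend on the root is shift invariant, hence almost surely constant.

*The two eigenvalues coincide.* Condition on both ends of the root edge having core degree at least three. Then $g_e$ and $g_{\bar e}$ are i.i.d. By the formula for $|a_e|^2$, the two eigenlines are orthogonal exactly when
$$\frac{\operatorname{Re}g_e}{y_e}+\frac{\operatorname{Re}g_{\bar e}}{y_{\bar e}}=0.$$
If this held almost surely, then $\operatorname{Re}g_e=0$ almost surely. But adding a leaf at the root of $T_e$ changes $1/g_e$ by $1/E$, and the resulting law is absolutely continuous with respect to the original one. This is a contradiction.

So with positive probability the eigenlines are not orthogonal, and then $H_e$ is scalar. Therefore $H_v=\beta I$ at all core vertices, for one deterministic $\beta$. Thus $O_v$ is Gaussian with covariance $(1-\beta)^{-1}I$. Dividing characteristic functions shows that $\varphi$ is Gaussian in $V_v$ with covariance $\sigma^2I$, where $\sigma$ is deterministic. The variance of $\varphi(v)$ is then $\sigma^2\operatorname{Im}\Gamma_{vv}$. ∎

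## 7. Proof of Theorem 1

Return to the limit in Section 5. Almost surely $Q$ lies in the support of its own law. So the $Q$-law of each finite combination $\sum c_\alpha\psi_\alpha$ is realizable, and Theorem 8 applies by Proposition 7(4). By parts (2) and (3), the conditional mean is zero and $\sigma^2=\sum c_\alpha^2/(\pi\rho(E))$. By the Cramér–Wold theorem,
$$\psi_\alpha(o)=\Big(\frac{\operatorname{Im}\Gamma_{oo}}{\pi\rho(E)}\Big)^{1/2}\gamma_\alpha,\tag{7.1}$$
where, given $(E,x,Q,T)$, the $\gamma_\alpha$ are independent standard Gaussians.

Multiply the $x_\alpha$ by $\pi\rho(E)$, keeping the same notation, and let $X=\sum_\alpha\delta_{x_\alpha}$. By (5.1), $\sum_\alpha(1+x_\alpha^2)^{-1}<\infty$. When $T$ is infinite, put
$$W(w)=\frac{M(w/(\pi\rho(E)))-\operatorname{Re}\Gamma_{oo}}{\operatorname{Im}\Gamma_{oo}}=i+\lim_{K\to\infty}\sum_\alpha\gamma_\alpha^2\Big(\frac1{x_\alpha-w}-\frac1{x_\alpha-iK}\Big).$$
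The second expression, a limit in probability, follows from Proposition 7(1). It shows that the conditional law $\mathcal L_E$ of $(X,W)$ given $(E,T)$ does not depend on $T$.

### 7.1. Rotation invariance

**Lemma 10.** For almost every $E$, under $\mathcal L_E$, the process $X$ is simple, and
$$W_t=\frac{W\cos t+\sin t}{\cos t-W\sin t}$$
has the same law as $W$ for every $t$.

*Proof.* If $o$ is a leaf, let $v$ be its neighbor and put $\tilde{\mathcal G}=\mathcal G-ov$. Let $F$ be an isomorphism-invariant function of a rooted graph, with $|F|\le1$, supported on root degree $k$. By (2.1),
$$\frac1N\mathbb E\sum_{o\text{ leaf}}F(\tilde{\mathcal G},v)=\frac1N\mathbb E\sum_vd_vF(\mathcal G,v)\sum_{o\ne v,\ o\text{ isolated}}p_o .$$
The last sum converges in probability to a positive constant. Given the degrees, the law of $\mathcal G$ is invariant under permuting vertices of equal degree. So $d_v$ may be replaced by the average weight of the vertices of degree $k$, which also converges. The right side is therefore $c_k\mathbb EF(\mathcal G,o)+o(1)$, uniformly in $F$, with $c_k>0$.

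Thus, conditionally on the root degree, $(\tilde{\mathcal G},v)$ has the same microscopic limit as $(\mathcal G,o)$. Pass to a joint limit of the two on the event that $o$ is a leaf. When $T$ is infinite, both $(X,W)$ and $(\tilde X,\tilde W)$ have conditional law $\mathcal L_E$ given $(E,T)$. By Schur's formula,
$$M=-\frac1{E+\tilde M},\qquad\Gamma_{oo}=-\frac1{E+g_{v\to o}} .$$

By interlacing, a multiple point of $X$ would also be a point of $\tilde X$. It would then give a common pole of $M$ and $\tilde M$, which is impossible. So $X$ is simple.

The two formulas also show that $W=\mathcal R(\tilde W)$, where $\mathcal R$ is the automorphism of $\mathbb C^+$ fixing $i$ with $\mathcal R'(i)=\Gamma_{oo}^2/|\Gamma_{oo}|^2\ne1$. So $\mathcal R$ almost surely belongs to the closed group of rotations about $i$ that preserve the law of $W$.

Attaching more and more leaves to $v$ sends $g_{v\to o}$ to $0$, and hence sends $\mathcal R'(i)$ to $1$. Each such modification has a law that is absolutely continuous with respect to the original one. So the group contains arbitrarily small nontrivial rotations, and is therefore the whole circle. ∎

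### 7.2. The loop equations

Work under $\mathcal L_E$, and define
$$\Xi(w)=\sum_\alpha\frac{\gamma_\alpha^2-1}{x_\alpha-w},\qquad s=W-\Xi .$$
Given $X$, the series converges almost surely and in every $L^n$, and $\Xi(iK)\to0$ in $L^2$. So $s$ is a Nevanlinna function with representing measure $X$ and no linear term, and $s(iK)\to i$ in probability. Since $X$ is simple, $s$ is a function of $W$. Let $s_t$ be the same function of $W_t$. Then $(W_t,s_t)$ has the law of $(W,s)$.

*A formula for $s_t$.* For $t\in(0,\pi)$, the Nevanlinna function $\ell=\log(W-\cot t)$ has bounded imaginary part, with boundary values $\pi\mathbf 1\{W<\cot t\}$. Therefore
$$\ell'(w)=\int_{\{W<\cot t\}}\frac{dx}{(x-w)^2}.$$
The domain of integration is a union of intervals. Their finite left endpoints are the poles of $W$, and their finite right endpoints are the poles of $W_t$. Comparing values at $w$ and $iK$ shows that $s-s_t-\ell'$ is constant.

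By the Schwarz–Pick lemma, $|\ell'(w)|\le|W'(w)|/\operatorname{Im}W(w)\le1/\operatorname{Im}w$. Letting $K\to\infty$ shows that the constant is zero. Hence
$$s_t=s+\frac{W'\sin t}{\cos t-W\sin t},\qquad|s_t(w)-s(w)|\le\frac1{\operatorname{Im}w}.\tag{7.2}$$
Differentiating in $t$ gives
$$\partial_tW_t=1+W_t^2,\qquad\partial_ts_t=W_t'.\tag{7.3}$$

*Moments.* Fix $w$ with $y=\operatorname{Im}w>0$. By the Marcinkiewicz–Zygmund inequality,
$$\mathbb E\big[|\Xi|^{2n}\mid X\big]\le C_n\Big(\sum_\alpha|x_\alpha-w|^{-2}\Big)^n\le C_n(|s|/y)^n .$$
If $|s|>L\ge2$ and $|W|\le1$, then $|\Xi|\ge|s|/2$. This event therefore has probability at most $C_n'(yL)^{-n}$.

Since $W_{\pi/2}=-1/W$, at least one of $|W|$ and $|W_{\pi/2}|$ is at most $1$. By (7.2) and Lemma 10,
$$\mathbb P(|s|>L+1/y)\le2C_n'(yL)^{-n}.$$
So $s$, $W$ and their derivatives have all moments, locally uniformly in $w$.

*Differentiation.* Extend all functions to the lower half-plane by reflection. Put $F=\prod_{j\ge2}s(w_j)$ and $F_j=\prod_{l\ne1,j}s(w_l)$. The expectation of $(W_t-s_t)(w_1)\prod_{j\ge2}s_t(w_j)$ does not depend on $t$. Integrate (7.3) in $t$ and use stationarity and the moment bounds. This gives
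$$\mathbb E\Big[(1+W^2-W')(w_1)\,F+\Xi(w_1)\sum_{j\ge2}W'(w_j)F_j\Big]=0 .$$
Since $\operatorname{Var}\gamma_\alpha^2=2$,
$$\mathbb E[W^2\mid X]=s^2+2s',\qquad\mathbb E[W'\mid X]=s',$$
$$\mathbb E[\Xi(w_1)W'(w_j)\mid X]=2\sum_\alpha\frac1{(x_\alpha-w_1)(x_\alpha-w_j)^2}=2\,\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}.$$
Substituting these identities gives exactly (2.2). By (F4), the conditional law of $X$ given $E$ is that of $\Theta$.

### 7.3. Conclusion

By inner regularity we may assume that $S\subset\Sigma\setminus\mathcal N$ is compact.

Suppose that (a) fails. Then along a subsequence there are sets $S_N\subset S$, with measure bounded below, on which the difference in (a) has a fixed sign and is bounded away from zero. Take $E$ uniform on $S_N$ in Section 5. Every subsequential limit of the point process has the law of $\Theta$, which is a contradiction.

For (b), take $E$ uniform on $S$. Since $\Theta$ has infinitely many points, no index was discarded in Section 5. So (7.1) gives weak convergence of the empirical law to $\Lambda_E$, in probability. Both laws have second moment $k$. Hence their $\mathcal W_2$ distance is bounded and tends to zero in probability. ∎

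## 8. Large fixed degree

**Proof of Theorem 2.** Let $V^*$ be the size-biased version of $V$, so that $u=-\mathbb E(z+V^*u)^{-1}$. The rescaled branch resolvent $\tilde g(z)=\sqrt d\,g(\sqrt dz)$ satisfies
$$\tilde g=-\Big(z+\frac1d\sum_{i\le n}\tilde g_i\Big)^{-1},\qquad n\sim\mathrm{Poi}(dV^*).$$
On $\mathcal D=I+i(0,1]$ we have $|u|\le1/(c_0\operatorname{Im}u)$, so $u$ stays in a compact subset of $\mathbb C^+$. Define
$$\theta_d(z)=\mathbb E[1\wedge\operatorname{Im}\tilde g],\qquad\theta(z)=\mathbb E\Big[1\wedge\operatorname{Im}\frac{-1}{z+V^*u(z)}\Big].$$
Choose $c>0$ with $\theta\ge2c$ on $\mathcal D$.

*Claim.* Let $d\to\infty$ and $z_d\in\mathcal D$, with either $\theta_d(z_d)\ge c$ or $\operatorname{Im}z_d=1$. Then $\theta_d(z_d)-\theta(z_d)\to0$.

In the first case, $\mathbb P(\operatorname{Im}\tilde g\ge c/2)\ge c/2$. The number of children with $\operatorname{Im}\tilde g_i\ge c/2$ then dominates $\mathrm{Poi}(dc_0c/2)$. Hence $|\tilde g|\le C:=8/(c_0c^2)$, except with probability $e^{-c'd}$. In the second case $|\tilde g|\le1\le C$ always.

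By a union bound, with probability $1-o(1)$ all children satisfy $|\tilde g_i|\le C$. The law of large numbers gives
$$\frac1d\sum_{i\le n}\tilde g_i-V^*u_d\to0\ \text{ in probability},\qquad u_d=\mathbb E[\tilde g;|\tilde g|\le C].$$
In the first case, $\operatorname{Im}u_d\ge c-o(1)$.

Pass to a subsequence along which $z_d\to z$, $u_d\to u_1$ and $u(z_d)\to u_2$. By bounded convergence, $u_1$ and $u_2$ are both fixed points in $\mathbb C^+$ of the map $u\mapsto-\mathbb E(z+V^*u)^{-1}$. This holomorphic self-map of $\mathbb C^+$ is not the identity, so $u_1=u_2$ by the Schwarz lemma. The claim follows.

For large $d$, the claim shows that $\theta_d>3c/2$ when $\operatorname{Im}z=1$, and that $\theta_d$ takes no value in $[c,3c/2]$ on $\mathcal D$. By continuity, $\theta_d>c$ throughout $\mathcal D$. Letting $\operatorname{Im}z\downarrow0$ gives $\rho>0$ almost everywhere on $\sqrt d\,I$. ∎

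**Proof of Corollary 3.** For $V=1$, the function $u$ is the Stieltjes transform of the semicircle law. So Theorem 2 applies to $I=[-2+\varepsilon,2-\varepsilon]$.

For Pareto $V$ on $(c_0,\infty)$, we show that Theorem 2 applies to every compact interval. Taking imaginary parts in the equation for $u$ gives
$$\mathbb E\frac{V^*}{|z+V^*u|^2}\le1.$$
So $(z+V^*u)^{-1}$ is bounded in $L^2$, and $u$ is bounded.

Suppose that $z_n\to z$ and $u(z_n)\to u\in\mathbb R$. Both this bound and the equation $u=-\mathbb E(z+V^*u)^{-1}$ pass to the limit. They force $z\in\mathbb R$ and $u\ne0$. The bound also prevents $z+vu$ from vanishing at any $v>c_0$, so $z+V^*u$ has the sign of $u$. The equation then gives $u$ the opposite sign, a contradiction.

In both cases Theorem 1 completes the proof. ∎
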